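\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\df}{def}
\newcommand{\eps}{\varepsilon}

\title{Locating the jump in hypergraph Ramsey theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F_k(N,\eps;q)$ be the largest $n$ such that every $q$-coloring of the $k$-subsets of an $N$-set has a set of at least $n$ vertices in which all but an $\eps$ fraction of the $k$-subsets have the same color. Erd\H os asked whether this function grows gradually with $\eps$ or by jumps. Its order is known for constant $\eps>0$, by work of Conlon, Fox and Sudakov and of Mubayi, and their results place the whole transition in the range $\eps=o(1)$. First, we prove for all $k\ge4$ and $q\ge2$ that this transition is a single jump: while $\eps$ changes by a constant factor, the function rises from an iterated logarithm to nearly $(\log N)^{1/(k-1)}$. For $q\ge4$ this also holds when $k=3$, and the jump occurs when $1/\eps$ has the order of the $(k-1)$-fold iterated logarithm of $N$. Second, we bound the Ramsey numbers of complete multipartite hypergraphs, saving an exponential in the dependence on the number of parts in the theorem of Conlon, Fox and Sudakov. Third, for $q\ge4$ we determine how the best constant $c$ with $F_k(N,\eps;q)\ge c(\log N)^{1/(k-1)}$ for all $N$ depends on $\eps$. For triples it is $2^{-\Theta(1/\eps)}$, which answers a question of the same three authors for four or more colors.
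\end{abstract}

\section{Introduction}

A $k$-graph is a family of $k$-element subsets, called edges, of a vertex set, and $K_n^k$ denotes the complete $k$-graph with $n$ vertices. For a $k$-graph $H$, the \emph{Ramsey number} $r(H;q)$ is the least $N$ for which each $q$-coloring of the edges of $K^k_N$ has a monochromatic copy of $H$. We abbreviate $r(K_n^k;q)$ to $r_k(n;q)$. A vertex set $S$ is \emph{$\eps$-monochromatic} if at least $(1-\eps)\binom{|S|}{k}$ of its $k$-subsets have the same color.

This paper concerns the passage from monochromatic to almost monochromatic sets. In Section~\ref{jump}, we consider a problem of Erd\H os~\cite{E90} on how the size of the largest guaranteed $\eps$-monochromatic set changes with $\eps$. We show that there is one jump even when $\eps$ may depend on $N$, and we locate it up to a constant factor. The main tool is a stepping-up lemma for weighted vertex sets, whose proof is built on the halving argument that Mubayi and Suk~\cite{MS} used to bound $r_4(5,n)$. In Section~\ref{partite}, we prove the upper bound on Ramsey numbers of complete multipartite $k$-graphs that is needed on the other side of the jump. In Section~\ref{constant}, we combine the two to solve, for at least four colors, a problem of Conlon, Fox and Sudakov~\cite{CFS11} on the best constant in their theorem on almost monochromatic sets.

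We write $\log$ for the binary logarithm, $\log_{(i)}$ for its $i$-fold iterate, and $[n]=\{1,\ldots,n\}$. Towers are given by $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. Constants hidden in asymptotic notation may depend on $k$ and $q$, but not on $\eps$ unless $\eps$ is said to be fixed.

\section{The jump of the function $F_k(N,\eps;q)$}\label{jump}

Let $F_k(N,\eps;q)$ be the minimum, over all $q$-colorings of $K_N^k$, of the size of the largest $\eps$-monochromatic set. At $\eps=0$ this is the inverse of the Ramsey number. Erd\H os and Rado~\cite{ER} proved that
\begin{equation}\label{er}
r_k(n;q)\le\twr_k(O(n)),\qquad\hbox{and hence}\qquad F_k(N,0;q)=\Omega(\log_{(k-1)}N).
\end{equation}
The stepping-up lemma of Erd\H os and Hajnal (see~\cite{GRS}) shows that this is tight for $q\ge4$, and it gives $F_k(N,0;2)=O((\log_{(k-2)}N)^{1/2})$ for $k\ge3$. On the other hand, $F_k(N,\eps;2)$ has order $(\log N)^{1/(k-1)}$ for fixed $\eps$ slightly below $1/2$. Erd\H os offered \$500 for an explanation of what happens in between (see also~\cite{CG,CFS10}).

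\begin{problem}[Erd\H os~\cite{E90}]\label{erdos}
As $\eps$ increases from $0$ to $1/2$, does $F_k(N,\eps;2)$ change continuously, or are there jumps? Is there only one?
\end{problem}

Conlon, Fox and Sudakov~\cite{CFS10} showed that for fixed $\eps>0$ the function is at least a positive power of $\log N$, with the power depending on $\eps$. In~\cite{CFS11} they obtained the right order $\sqrt{\log N}$ for $k=3$. Very recently, Mubayi~\cite{M} proved that for a fixed $k$-graph $H$, every large $N$-vertex $k$-graph with a fixed positive density of copies of $H$ contains a blow-up of $H$ with parts of size $\Omega((\log N)^{1/(k-1)})$. It follows that $F_k(N,\eps;2)=\Theta((\log N)^{1/(k-1)})$ for every $k$ and every fixed $0<\eps<1/2$, which answers Problem~\ref{erdos} for constant $\eps$.

For a given large $N$, then, the whole climb from an iterated logarithm to a power of $\log N$ happens while $\eps=o(1)$, and these results do not say where or how. One might expect it to pass through each intermediate number of logarithms in turn, as is the case in the off-diagonal problem of Erd\H os and Hajnal~\cite{MS20}. Our main result shows that the entire climb takes place between two constant multiples of a single threshold.

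\begin{theorem}\label{main}
Fix $k\ge3$ and $q\ge2$, with $q\ge4$ if $k=3$. There is a function $\theta=\theta_k(N;q)$ with the following properties.
\begin{enumerate}
\item If $0\le\eps\le\theta/2$, then $F_k(N,\eps;q)\le k^2/\theta$.

\item For every $\eta>0$ there is $C=C(k,q,\eta)$ such that, if $N$ is sufficiently large and $\eps\ge C\theta$, then
$$F_k(N,\eps;q)\ge(\log N)^{\frac1{k-1}-\eta}.$$

\item If $q\ge4$, then $1/\theta=\Theta(\log_{(k-1)}N)$. For every $q$, writing $n_0=F_k(N,0;q)$, we have
$$\Omega(n_0)\le 1/\theta\le O(n_0^{k-1})\qquad\hbox{and}\qquad 1/\theta=O\big((\log_{(k-2)}N)^{1/2}\big).$$
\end{enumerate}
\end{theorem}

With four colors, for instance, $F_k(N,\eps;4)$ stays within a constant factor of its value at $\eps=0$ until $\eps=c/\log_{(k-1)}N$, and it has nearly its final size by $\eps=C/\log_{(k-1)}N$. With two colors and $k\ge4$, the theorem gives a single jump even though the tower height of $r_k(n;2)$ is not known. For $k=3$ and $q=2$, the existence of such a jump would imply that $r_3(n;2)$ is not $2^{O(n^2)}$, which is open.

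The exponent $1/(k-1)$ is best possible. In a random $2$-coloring, a given $n$-set is $\frac14$-monochromatic with probability at most $2\exp(-\binom nk/8)$, so the union bound gives
\begin{equation}\label{random}
F_k(N,1/4;q)\le F_k(N,1/4;2)=O\big((\log N)^{1/(k-1)}\big)\qquad\hbox{for all }k\ge2.
\end{equation}

The threshold $\theta$ is defined by a weighted Ramsey problem.

\begin{definition}
Let $k\ge2$ and let $\chi$ be a $q$-coloring of the $k$-subsets of a finite set $V$. A tuple in $V^k$ is \emph{$i$-good} if its entries are distinct and form an edge of color $i$, and is \emph{$i$-bad} otherwise. The \emph{defect} $\df(\chi)$ is the minimum, over all colors $i$ and all probability measures $\mu$ on $V$, of the probability that $k$ independent samples from $\mu$ form an $i$-bad tuple. Let $\theta_k(N;q)$ be the maximum defect of a $q$-coloring of $K_N^k$.
\end{definition}

Thus $1-\df(\chi)$ is the largest normalized Lagrangian of a color class, in the sense of~\cite{FR,MoS}. By restricting colorings to subsets and by leaving colors unused, we see that $\theta_k(N;q)$ is nonincreasing in $N$ and nondecreasing in $q$. We will often use two simple facts. Suppose that $k$ samples from $\mu$ are $i$-bad with probability $\gamma$. Then two samples from $\mu$ coincide with probability at most $\gamma$. Also, if each of the $k$ samples is conditioned to lie in some set of measure at least $\beta$, then they are $i$-bad with probability at most $\beta^{-k}\gamma$.

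\begin{lemma}\label{basic}
Let $\chi$ be a coloring of a complete $k$-graph and let $n\ge k\ge2$.
\begin{enumerate}
\item[(a)] If $S\neq\emptyset$ is $\eps$-monochromatic, then $\df(\chi)\le\eps+\binom k2/|S|$.
\item[(b)] If no $n$-set is monochromatic, then $\df(\chi)\ge n/\binom{2n}k$.
\item[(c)] If no $n$-set is $\frac14$-monochromatic, then $\df(\chi)\ge1/(2n+4^{k+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the uniform measure on $S$. For the other parts, let $\mu$ and $i$ attain $\gamma=\df(\chi)$, and draw $X_1,\ldots,X_{2n}$ independently from $\mu$. Let $Y$ count the $k$-sets of indices that give an $i$-bad tuple, and let $Z$ count the pairs of indices that give the same vertex. Then $\mathbb EY=\gamma\binom{2n}k$ and $\mathbb EZ\le2n^2\gamma$.

If $Y\le n$, then deleting one index from each bad $k$-set leaves at least $n$ distinct vertices that form a clique of color $i$. So in (b) we always have $Y>n$, and the bound follows. If $Z\le n$, then the sample contains $n$ distinct vertices. So in (c) we always have $Z>n$ or $Y>\frac14\binom nk$. Since $\binom{2n}k/\binom nk\le\binom{2k}k\le4^k$, this gives
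$$1\le\frac{\mathbb EZ}n+\frac{4\,\mathbb EY}{\binom nk}\le(2n+4^{k+1})\gamma.\qedhere$$
\end{proof}

Applying part (b) to the known Ramsey colorings gives only $\theta_k(N;4)=\Omega((\log_{(k-1)}N)^{1-k})$. To get the right order, we show that stepping up preserves the defect itself.

\begin{theorem}\label{stepup}
Let $q\ge2$ and $b_k=k^{-2}2^{-11k}$. For every $M\ge1$ we have
$$\theta_k(2^M;q)\ge b_k\,\theta_{k-1}(M;q)\quad\hbox{for }k\ge4,\qquad\hbox{and}\qquad\theta_3(2^M;2q)\ge b_3\,\theta_2(M;q).$$
\end{theorem}

\begin{proof}
The coloring is that of Erd\H os and Hajnal. To analyze it, we adapt the proof of \cite[Theorem~2.4]{MS}, which repeatedly passes to the larger side of a split and labels each step white or black. We pass to the heavier side instead, and we keep all of the discarded vertices.

Let $\phi$ be a $q$-coloring of the $(k-1)$-subsets of $\{0,\ldots,M-1\}$ with maximum defect, and let $V=\{0,\ldots,2^M-1\}$. For distinct $a,b\in V$, let $\delta(a,b)$ be the highest position in which their binary expansions differ. The following facts are immediate from the expansions.

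\begin{description}
\item[Property A:] If $a<b<c$, then $\delta(a,b)\ne\delta(b,c)$.

\item[Property B:] Let $x,y,z$ be distinct. If $\delta(x,z)>\delta(y,z)$, then $\delta(x,y)=\delta(x,z)$, and $x<y$ holds exactly when $x<z$. If $\delta(x,z)=\delta(y,z)$, then $\delta(x,y)<\delta(x,z)$.
\end{description}

For vertices $a_1<\cdots<a_k$, put $\delta_t=\delta(a_t,a_{t+1})$. When $k\ge4$, define
$$\chi(a_1,\ldots,a_k)=\begin{cases}
\phi(\{\delta_1,\ldots,\delta_{k-1}\})&\hbox{if $\delta_1,\ldots,\delta_{k-1}$ is monotone,}\\
1&\hbox{if it is not monotone and $\delta_1<\delta_2$,}\\
2&\hbox{if it is not monotone and $\delta_1>\delta_2$.}
\end{cases}$$
When $k=3$, let $\chi(a_1,a_2,a_3)$ be the pair consisting of $\phi(\{\delta_1,\delta_2\})$ and the sign of $\delta_2-\delta_1$.

Let $\mu$ and $i$ attain $\gamma=\df(\chi)$, and set $\beta=2^{-11}$. We must show that $\df(\phi)\le k^2\beta^{-k}\gamma$. If some vertex has measure greater than $4^{-5}$, then $\gamma>4^{-10}>\beta^k$ and we are done. So assume that there is no such vertex.

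\begin{claim}\label{bands}
There are a vertex $z$ and sets $U,W,D\subset V\setminus\{z\}$, each of measure at least $\beta$, such that $U\cup W\cup D$ lies entirely on one side of $z$, and
$$\delta(u,z)>\delta(w,z)>\delta(d,z)\qquad\hbox{for all }u\in U,\ w\in W,\ d\in D.$$
\end{claim}

\begin{proof}
Start with $S_M=V$. Given the interval $S_{t+1}$, cut it into two intervals of length $2^t$, and let $S_t$ be one with $\mu(S_t)\ge\mu(S_{t+1})/2$. We end with a single vertex $S_0=\{z\}$, and $S_{t+1}\setminus S_t$ consists of the vertices $x$ with $\delta(x,z)=t$.

For $0\le h\le5$, let $t_h$ be the largest $t$ with $\mu(S_t)\le4^{-h}$. This exists because $\mu(S_0)\le4^{-5}$. We have $t_0=M$, and $\mu(S_{t_h})>4^{-h}/2$ for each $h$ by maximality. Hence for $1\le h\le5$ the set $B_h=S_{t_{h-1}}\setminus S_{t_h}$ satisfies
$$\mu(B_h)\ge\tfrac12\,4^{-(h-1)}-4^{-h}=4^{-h}\ge2\beta.$$
Its elements $x$ have $t_h\le\delta(x,z)<t_{h-1}$. Label $B_h$ \emph{white} if at least half of its measure lies on vertices smaller than $z$, and \emph{black} otherwise. Three of the five sets have the same label. Their parts on the corresponding side of $z$, in order of increasing $h$, are the sets $U,W,D$.
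\end{proof}

Call $\delta(x,z)$ the \emph{level} of a vertex $x\ne z$. Let $p_j$ be the measure of the set of vertices of level $j$ in $W$, and let $\sigma=\sum_jp_j^2$. The next claim says that two samples from $W$ rarely have the same level.

\begin{claim}\label{collision}
We have $\sigma\beta^{k-2}\le\gamma$.
\end{claim}

\begin{proof}
Draw $X_1,\ldots,X_k$ independently from $\mu$, and assign to each of $X_3,\ldots,X_k$ one of the sets $U,D$. With probability at least $\sigma\beta^{k-2}$, the vertices $X_1,X_2$ lie in $W$ and have the same level, while the other samples lie in their assigned sets. So it is enough to find an assignment for which every such tuple is $i$-bad.

A tuple with a repeated entry is $i$-bad. Otherwise, list its entries as $a_1<\cdots<a_k$ and let $j$ be the level of $X_1$ and $X_2$. All of the relations below follow from Property B, and those involving $\delta_3$ are to be omitted when $k=3$.

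\emph{Case 1.} Suppose the three sets lie to the left of $z$, so that they appear in the order $U,W,D$. If all of $X_3,\ldots,X_k$ are assigned to $D$, then $\{X_1,X_2\}=\{a_1,a_2\}$ and $\delta_1<\delta_2=j>\delta_3$. If exactly one is assigned to $U$, then $\{X_1,X_2\}=\{a_2,a_3\}$, and we have $\delta_1>j>\delta_2$ and $\delta_3=j$.

\emph{Case 2.} Suppose they lie to the right of $z$, so that they appear in the order $D,W,U$. If exactly one sample is assigned to $D$, then $\{X_1,X_2\}=\{a_2,a_3\}$, and we have $\delta_1=j>\delta_2$ and $\delta_3>j$. If $k\ge4$ and exactly two are assigned to $D$, then $\{X_1,X_2\}=\{a_3,a_4\}$ and $\delta_1<\delta_2=j>\delta_3$. If $k=3$ and $X_3$ is assigned to $U$, then $\delta_1<j<\delta_2$.

When $k\ge4$, each case provides one assignment that forces color $1$ and another that forces color $2$. When $k=3$, each case provides assignments that force either sign of $\delta_2-\delta_1$. One of the two assignments therefore excludes color $i$.
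\end{proof}

Now draw $X_1,\ldots,X_{k-1}$ from $\mu$ conditioned on $W$, and $X_k$ from $\mu$ conditioned on $D$, all independently. The levels $J_1,\ldots,J_{k-1}$ of the first $k-1$ samples are independent and identically distributed vertices of $\phi$. By Claim~\ref{collision}, two given levels coincide with probability at most $\sigma\beta^{-2}\le\beta^{-k}\gamma$. Also, $(X_1,\ldots,X_k)$ is $i$-bad with probability at most $\beta^{-k}\gamma$.

Suppose that $J_1,\ldots,J_{k-1}$ are distinct and $(X_1,\ldots,X_k)$ is $i$-good. The $k$ vertices then lie on one side of $z$ and have distinct levels, of which the level of $X_k$ is the smallest. By Property B, their sequence $\delta_1,\ldots,\delta_{k-1}$ is monotone and its set of values is $\{J_1,\ldots,J_{k-1}\}$. Hence $\phi(\{J_1,\ldots,J_{k-1}\})$ equals $i$, or the first coordinate of $i$ when $k=3$. We conclude that
$$\df(\phi)\le\left(\binom{k-1}2+1\right)\beta^{-k}\gamma\le k^2\beta^{-k}\gamma.\qedhere$$
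\end{proof}

For two colors we do not know the order of $\theta_k(M;q)$, so we need a separate argument to see that it changes slowly with $M$. We use the standard lexicographic product, modified so that edges of mixed type can be made to take either of two colors.

\begin{lemma}\label{square}
For $k\ge3$, $q\ge2$ and $M\ge1$, we have $\theta_k(M^2;q)\ge10^{-k}\,\theta_k(M;q)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a $q$-coloring of the $k$-subsets of $[M]$ with maximum defect. Given distinct points $(x_1,y_1),\ldots,(x_k,y_k)$ of $[M]^2$ with $x_1\le\cdots\le x_k$, let $\chi$ give them color $\phi(\{x_1,\ldots,x_k\})$ if the $x_t$ are all distinct, and color $\phi(\{y_1,\ldots,y_k\})$ if the $x_t$ are all equal. In the remaining cases, use color $1$ if $x_1=x_2$ and color $2$ if $x_1<x_2$. Let $\mu$ and $i$ attain $\gamma=\df(\chi)$, and let $p_x$ be the measure of the row $\{x\}\times[M]$.

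\emph{Case 1.} Suppose $p_x\ge1/10$ for some $x$. On this row $\chi$ is a copy of $\phi$, so conditioning on it gives $\df(\phi)\le10^k\gamma$.

\emph{Case 2.} Suppose $p_x<1/10$ for all $x$. Greedily split the rows into three consecutive blocks $V_1,V_2,V_3$, each of measure at least $1/5$. Let $\sigma$ be the sum of $p_x^2$ over the rows in $V_2$. Consider a tuple whose first two entries lie in a common row of $V_2$. If its other entries lie in $V_3$, then it has a repeated entry or has color $1$. If its third entry lies in $V_1$ and the rest lie in $V_3$, then it has a repeated entry or has color $2$. Each of these two events has probability at least $\sigma5^{2-k}$, and one of them forces the tuple to be $i$-bad. Hence $25\sigma\le5^k\gamma$.

Draw $k$ independent points from $\mu$ conditioned on $V_2$. Two given points share a row with probability at most $25\sigma$, and the tuple is $i$-bad with probability at most $5^k\gamma$. If the rows are distinct and the tuple is $i$-good, then the tuple of rows is $i$-good for $\phi$. Therefore $\df(\phi)\le(\binom k2+1)5^k\gamma\le10^k\gamma$.
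\end{proof}

The last ingredient goes in the opposite direction to Theorem~\ref{stepup}. It is proved in Section~\ref{partite}.

\begin{lemma}\label{stepdown}
Let $R\ge k\ge3$, $q\ge2$ and $s\ge1$ be integers, and let $N\ge q^{2R^ks^{k-1}}$. For every $q$-coloring $\chi$ of $K_N^k$, there are disjoint vertex sets $A_1,\ldots,A_R$ of size $s$ and a $q$-coloring $\phi$ of the $(k-1)$-subsets of $[R]$ such that
$$\chi(\{v_1,\ldots,v_k\})=\phi(\{j_1,\ldots,j_{k-1}\})$$
whenever $j_1<\cdots<j_k$ and $v_t\in A_{j_t}$ for each $t$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta=\theta_k(N;q)$. For part 1, take a coloring with defect $\theta$. If $\eps\le\theta/2$ and $S$ is $\eps$-monochromatic, then Lemma~\ref{basic}(a) gives $|S|\le2\binom k2/\theta\le k^2/\theta$.

Next we prove part 3. Parts (a) and (b) of Lemma~\ref{basic} give $\Omega(n_0)\le1/\theta\le O(n_0^{k-1})$. Together with (\ref{er}), the first of these shows that
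\begin{equation}\label{thetaup}
\theta_k(N;q)=O(1/\log_{(k-1)}N)\qquad\hbox{for all }k,q\ge2.
\end{equation}
By (\ref{random}) and Lemma~\ref{basic}(c), we have $\theta_2(M;2)=\Omega(1/\log M)$ and $\theta_3(M;2)=\Omega(1/\sqrt{\log M})$. The former and the case $k=3$ of Theorem~\ref{stepup} give $\theta_3(M;4)=\Omega(1/\log\log M)$. For $k\ge4$, Theorem~\ref{stepup} and monotonicity give
\begin{equation}\label{recur}
\theta_k(N;q)\ge b_k\,\theta_{k-1}(\lceil\log N\rceil;q),
\end{equation}
and the remaining estimates in part 3 follow by induction on $k$.

For part 2, we may assume that $\eta<1/(2k)$. Fix an integer $h$ with $k2^{-h}<\eta$, and set
$$M=\lceil\log N\rceil,\qquad R=\big\lceil M^{2^{-h}}\big\rceil,\qquad s=\big\lceil2(\log N)^{\frac1{k-1}-\eta}\big\rceil.$$
We claim that $\theta_{k-1}(R;q)\le C_0\theta$ for some $C_0=C_0(k,q,\eta)$. For $k\ge4$, this follows from (\ref{recur}) and $h$ applications of Lemma~\ref{square} in uniformity $k-1$, since $R^{2^h}\ge M$. For $k=3$ and $q\ge4$, it follows from $\theta_2(R;q)=O(1/\log R)$ and $\theta=\Omega(1/\log\log N)$. Put $C=k2^{k-1}C_0$, and let $\eps\ge C\theta$.

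For large $N$ we have $R\ge k$ and $s\ge2R$, and moreover $R^ks^{k-1}=o(\log N)$. Given any $q$-coloring $\chi$ of $K_N^k$, we can therefore take $A_1,\ldots,A_R$ and $\phi$ as in Lemma~\ref{stepdown}. Let a measure $\nu$ on $[R]$ and a color $i$ attain $\df(\phi)\le C_0\theta$. Form $S$ by taking $\lfloor s\nu(j)\rfloor$ vertices from each $A_j$. Then $|S|\ge s-R\ge s/2$, so a uniformly random vertex of $S$ lies in $A_j$ with probability at most $2\nu(j)$.

Draw $k$ independent uniform vertices from $S$, and let $J_1,\ldots,J_k$ be the indices of their parts. Each of the $k$ tuples obtained by omitting one $J_t$ is $i$-bad for $\phi$ with probability at most $2^{k-1}C_0\theta$. So with probability at least $1-\eps$, all $k$ of these tuples are $i$-good. In that event $J_1,\ldots,J_k$ are distinct, because $k\ge3$, and the $k$ vertices form an edge of color $i$. Thus $S$ is $\eps$-monochromatic, and it has at least $(\log N)^{1/(k-1)-\eta}$ vertices.
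\end{proof}

\section{Ramsey numbers for complete multipartite hypergraphs}\label{partite}

Let $K_d^k(s)$ be the $k$-graph with $d$ parts of size $s$ whose edges are the $k$-sets that meet $k$ different parts. Answering a question of Erd\H os and Hajnal~\cite{EH89}, Conlon, Fox and Sudakov~\cite{CFS11} proved that
$$r(K_d^3(s);q)\le2^{q^{2r}s^2},\qquad\hbox{where }r=r_2(d-1;q).$$
For fixed $d$ and every $k$, the bound $r(K_d^k(s);q)=2^{O(s^{k-1})}$ follows from the theorem of Mubayi~\cite{M}, so the exponent $k-1$ below is due to him. What matters for us is the dependence on $d$, which is allowed to grow with $s$.

\begin{theorem}\label{multi}
Let $d\ge k\ge3$ and $q\ge2$, and set $R=r_{k-1}(d-1;q)+1$. For every $s\ge1$,
$$r(K_d^k(s);q)\le q^{2R^ks^{k-1}}.$$
\end{theorem}

For $k=3$ this replaces the factor $q^{2r}$ above by $O(r^3)$. The theorem follows at once from Lemma~\ref{stepdown}. Indeed, $\phi$ has a monochromatic set of $d-1$ indices in $[R-1]$, and the corresponding sets $A_j$, together with $A_R$, are the parts of a monochromatic $K_d^k(s)$.

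As in~\cite{CFS11}, we prove the lemma by running the argument of Erd\H os and Rado with sets in place of vertices. There the sets shrink in every round. We avoid this by working with a random sample and replacing each class by copies of one of its members. This is a form of Zykov's symmetrization~\cite{Z}, carried out with H\"older's inequality; Conlon and Lee~\cite{CL} use that inequality in a related way.

\begin{proof}[Proof of Lemma~\ref{stepdown}]
Let $n=2Rs$ and partition $[n]$ into sets $I_1,\ldots,I_R$ of size $2s$. Let $x_1,\ldots,x_n$ be independent uniform vertices of $K_N^k$. Extend $\chi$ by giving color $1$ to all sets with fewer than $k$ vertices. For $0\le j\le R-1$, consider the partition
$$\mathcal P_j=\{I_1,\ldots,I_j,\ I_{j+1}\cup\cdots\cup I_R\},$$
and let $E_j$ be the family of $k$-subsets of $[n]$ that have at most one element in each class of $\mathcal P_j$. Thus $\emptyset=E_0\subset E_1\subset\cdots\subset E_{R-1}$. For $\psi:E_j\to[q]$, let $p(\psi)$ be the probability that
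\begin{equation}\label{agree}
\chi(\{x_a:a\in e\})=\psi(e)
\end{equation}
holds for all $e\in E_j$. Call $\psi$ \emph{symmetric} if $\psi(e)$ depends only on which classes of $\mathcal P_j$ meet $e$.

\begin{claim}\label{holder}
Let $\psi:E_j\to[q]$ and $J\in\mathcal P_j$. For $a\in J$, let $\psi_a(e)=\psi((e\setminus J)\cup\{a\})$ if $e$ meets $J$, and let $\psi_a(e)=\psi(e)$ otherwise. Then $p(\psi_a)\ge p(\psi)$ for some $a\in J$.
\end{claim}

\begin{proof}
Condition on the vertices $x_b$ with $b\notin J$. Let $G$ be the indicator that (\ref{agree}) holds for all $e\in E_j$ disjoint from $J$. For $a\in J$, let $G_a$ be the conditional probability that it holds for all $e\in E_j$ containing $a$. No member of $E_j$ has two elements in $J$, and the vertices $x_a$ with $a\in J$ are independent and identically distributed. Hence $p(\psi)=\mathbb E[G\prod_{a\in J}G_a]$ and $p(\psi_a)=\mathbb E[G\,G_a^{|J|}]$. H\"older's inequality now gives $p(\psi)\le\prod_{a\in J}p(\psi_a)^{1/|J|}$.
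\end{proof}

We construct symmetric colorings $\psi_j:E_j\to[q]$, each extending the previous one, such that
$$p(\psi_j)\ge q^{-|E_j|}.$$
Let $\psi_0$ be the empty coloring. Given $\psi_{j-1}$, the probabilities of its extensions to $E_j$ add up to $p(\psi_{j-1})$. There are $q^{|E_j|-|E_{j-1}|}$ extensions, so one of them, say $\psi$, has $p(\psi)\ge q^{-|E_j|}$. Apply Claim~\ref{holder} to the classes of $\mathcal P_j$ one after another, and let $\psi_j$ be the result. Then $p(\psi_j)\ge p(\psi)$. Moreover, a representative has been chosen in each class, and $\psi_j(e)=\psi(e^*)$, where $e^*$ consists of the representatives of the classes that meet $e$. In particular, $\psi_j$ is symmetric. If $e\in E_{j-1}$, then $e^*$ meets the same classes of $\mathcal P_{j-1}$ as $e$, so $\psi_j(e)=\psi_{j-1}(e^*)=\psi_{j-1}(e)$. Thus $\psi_j$ extends $\psi_{j-1}$.

Suppose that $e$ has one element in each of $I_{j_1},\ldots,I_{j_k}$, where $j_1<\cdots<j_k$, and let $j=j_{k-1}$. Then $e\in E_j$, and the classes of $\mathcal P_j$ that meet $e$ are determined by $j_1,\ldots,j_{k-1}$. Hence $\psi_{R-1}(e)=\psi_j(e)$ depends only on these indices, and we call this color $\phi(\{j_1,\ldots,j_{k-1}\})$. On sets containing $R$ we define $\phi$ arbitrarily.

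It remains to make the vertices distinct. Call an index $a$ a \emph{repeat} if $x_a=x_b$ for some $b<a$. Whatever the earlier vertices are, $a$ is a repeat with probability at most $n/N$. So there are at least $s$ repeats with probability at most $(n^2/N)^s$. Since $R\ge k\ge3$, we have
$$\frac1s\binom nk\le\frac43R^ks^{k-1}\qquad\hbox{and}\qquad n^2\le2^{2Rs}<q^{\frac23R^ks^{k-1}}.$$
Consequently $(n^2/N)^s<q^{-\binom nk}\le p(\psi_{R-1})$. There is therefore an outcome with fewer than $s$ repeats in which (\ref{agree}) holds for $\psi_{R-1}$ and all $e\in E_{R-1}$. Choose $s$ indices in each $I_j$ that are not repeats, and let $A_j$ be the set of corresponding vertices. These sets are disjoint, have size $s$, and are colored as required.
\end{proof}

\section{The best constant for almost monochromatic sets}\label{constant}

The main theorem of~\cite{CFS11} states that $F_3(N,\eps;q)\ge c\sqrt{\log N}$ for some $c=c(\eps,q)>0$, and its proof gives $c=2^{-2^{O(1/\eps)}}$. Conlon, Fox and Sudakov~\cite[Section~4]{CFS11} asked for the best possible dependence of $c$ on $\eps$, and they expected that it is not doubly exponential. For every $k\ge3$, let us write
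$$c_k(\eps;q)=\inf_{N\ge2}\frac{F_k(N,\eps;q)}{(\log N)^{1/(k-1)}}$$
for the best constant that is valid for all $N$. We confirm their expectation for every number of colors, and we determine the dependence when there are at least four.

\begin{theorem}\label{best}
Fix $k\ge3$ and $q\ge2$, and let $\eps>0$ be sufficiently small. Then $1/c_k(\eps;q)\le\twr_{k-1}(O(1/\eps))$. If $q\ge4$, then
$$1/c_k(\eps;q)=\twr_{k-1}(\Theta(1/\eps)).$$
In particular, $c_3(\eps;q)=2^{-\Theta(1/\eps)}$ for $q\ge4$.
\end{theorem}

\begin{proof}
Let $d=\lceil k^2/\eps\rceil$ and $R=r_{k-1}(d-1;q)+1$. At most a $\binom k2/d\le\eps$ fraction of the $k$-sets of vertices of $K_d^k(s)$ are non-edges, so a monochromatic copy of $K_d^k(s)$ spans an $\eps$-monochromatic set. Given $N\ge2$, put
$$y=\left(\frac{\log N}{2R^k\log q}\right)^{1/(k-1)}.$$
If $y\ge1$, then Theorem~\ref{multi} with $s=\lfloor y\rfloor$ gives $F_k(N,\eps;q)\ge ds\ge y$. If $y<1$, then $F_k(N,\eps;q)\ge y$ holds trivially. By (\ref{er}), it follows that
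\begin{equation}\label{clow}
1/c_k(\eps;q)\le(2R^k\log q)^{1/(k-1)}\le\twr_{k-1}(O(1/\eps)).
\end{equation}

Now let $q\ge4$. By part 3 of Theorem~\ref{main}, there is $a>0$ such that $\theta_k(N;q)\ge a/\log_{(k-1)}N$ for all large $N$. Take $x=\lfloor a/(2\eps)\rfloor$ and $N=\twr_k(x)$. Then $\theta_k(N;q)\ge a/x\ge2\eps$, so part 1 of Theorem~\ref{main} gives $F_k(N,\eps;q)\le k^2x/a$. For small $\eps$ we obtain
$$1/c_k(\eps;q)\ge\frac{a\,\twr_{k-1}(x)^{1/(k-1)}}{k^2x}\ge\twr_{k-1}(x/k).\qedhere$$
\end{proof}

Two questions remain. First, we do not know whether the second assertion of Theorem~\ref{best} holds for $q=2$ or $q=3$. By (\ref{clow}), proving it for $q=2$ and some $k\ge4$ would give $r_{k-1}(n;2)\ge\twr_{k-1}(\Omega(n))$, which is the conjecture of Erd\H os, Hajnal and Rado~\cite{EHR} in that uniformity. Second, our upper bound on $c_k(\eps;q)$ uses a value of $N$ that depends on $\eps$. A larger constant may be valid if one fixes $\eps$ and considers only $N\ge N_0(\eps)$.

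\end{document}
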